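\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\SM}{\overline{\mathcal M}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\bA}{\mathbb A}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}

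\begin{document}

\title[Curves with double points over the integers]{Weakly proper moduli stacks of curves with double points over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alper, Smyth and van der Wyck introduced a sequence of weakly proper moduli stacks of curves with $A_k$-singularities, for $k\le 4$ and in characteristic zero. We extend it to all $k$ (to $k\le 2g-2$ for unpointed curves), to stable maps, and to the base $\Spec\ZZ$, characteristic two included. The stacks belong to a family indexed by convex cones of weights, and each has a proper adequate moduli space. The proof identifies the stable limits of a family with the maxima of a linear function on a polyhedral set attached to its Berkovich curve. We also show that the original definition cannot be continued verbatim past $k=4$, and that the moduli spaces need not be projective.
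\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The first steps of the Hassett--Keel program replace elliptic tails by cusps, elliptic bridges by tacnodes, and Weierstrass tails of genus two by ramphoid cusps \cite{Sch,HH1,HH2,AFSW}. In \cite{ASW}, Alper, Smyth and van der Wyck put these steps in a common form. For $k\in\{2,3,4\}$ and in characteristic zero, they defined open immersions
\[
\SM_{g,n}(A_k^-)\hookrightarrow\SM_{g,n}(A_k)\hookleftarrow\SM_{g,n}(A_k^+),
\]
and their main theorem states that these stacks are \emph{weakly proper}: every one-parameter family has a limit, and the closed limit is unique. Projective good moduli spaces were constructed in \cite{AFS1,AFS2}. In arbitrary genus, the furthest result we know is due to Gori, Modin and Pernice \cite{GMP1,GMP2,GMP3}. Their stack of admissible $A_r$-stable curves has a proper good moduli space for $r\le5$, if the characteristic is zero or large in terms of $(g,n,r)$.

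In this paper we treat double points of every order in every characteristic. We work with maps of degree $d$ from $n$-pointed curves of genus $g$ to $\PP^e$; curves are the case $d=e=0$. We drop $g,n,d,e$ from the notation.

An \emph{$H_k$-subcurve} is a contracted hyperelliptic tail of genus $k/2$ attached at a Weierstrass point, or a contracted hyperelliptic bridge of genus $(k-1)/2$ whose two ends are conjugate (Definition \ref{D:subcurve}). Given $w=(w_2,\dots,w_r)$, we give weight $w_k$ both to $A_k$-singularities and to $H_k$-subcurves, and weight zero to nodes and smooth points. A map from a curve with at worst $A_r$-singularities, satisfying the usual ampleness condition, is \emph{$w$-stable} if no collection of disjoint $H$-subcurves weighs more than the set of points at which it is attached (Definition \ref{D:stable}).

\begin{defn}\label{D:admissible}
Let $r\ge1$. A real vector $w=(w_2,\dots,w_r)$ is \emph{admissible} if
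\begin{enumerate}[label=(W\arabic*)]
\item $w_k>0$ for $k<r$, and $w_r\ge0$;
\item $w_a>w_l$ whenever $a<r$ is even and $l$ is odd;
\item in the case $n=d=0$, we have $r\le 2g-2$, and $w_{2g-k}>w_k$ for $g<k\le r$.
\end{enumerate}
\end{defn}

Our main result, proved in Section \ref{S:proof}, is the following.

\begin{theorem}\label{T:main}
Let $w$ be admissible.
\begin{enumerate}
\item $w$-stability is an open condition, and the stack $\SM(w)$ of $w$-stable maps is a weakly proper algebraic stack over $\Spec\ZZ$.
\item $\SM(w)$ has an adequate moduli space, which is a proper algebraic space over $\ZZ$. Over $\mathbb Q$ it is a good moduli space.
\item If $w'$ is admissible and close enough to $w$, then $\SM(w')$ is an open substack of $\SM(w)$.
\end{enumerate}
\end{theorem}

A suitable path of weights continues the sequence of \cite{ASW}.

\begin{theorem}\label{T:tower}
Let $k\ge2$, with $k\le 2g-2$ if $n=d=0$. Among the stacks $\SM(w)$ there are three, related by open immersions
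\[
\SM(A_k^-)\hookrightarrow\SM(A_k)\hookleftarrow\SM(A_k^+),
\]
with the following properties.
\begin{enumerate}
\item $\SM(A_2^-)$ is the stack of stable maps, and $\SM(A_k^-)$ is the locus in $\SM(A_k)$ with no $A_k$-singularity. No curve in $\SM(A_k^+)$ has a nodally attached $H_k$-subcurve.
\item If $k=2$ or $k$ is odd, then $\SM(A_k^+)=\SM(A_{k+1}^-)$. Otherwise these two stacks are joined by finitely many diagrams $\SM(w^-)\hookrightarrow\SM(w)\hookleftarrow\SM(w^+)$ with $r=k$.
\item For $k\le4$ and $d=e=0$, the fibers over $\CC$ are the stacks of \cite{ASW}, where $A_4^+$-stability has its final form from \cite{AFSW}, which also excludes Weierstrass chains.
\end{enumerate}
\end{theorem}

The new singularities do occur. An irreducible curve with at worst $A_r$-singularities has no $H$-subcurve, and so is $w$-stable, if $n\ge3$ or if its normalization is not a double cover of $\PP^1$.

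\medskip\noindent\textbf{Remark.}
One would like two further improvements, and both are false (Section \ref{S:limits}). First, the definition in \cite{ASW} makes sense for all $k$, but for $k=5$ it is not an open condition. This is the reason for (W2) and for the extra diagrams in Theorem \ref{T:tower}(2). Second, for unpointed complex curves with $r\ge7$ and $g\ge7$, none of our moduli spaces is projective; a non-projective example with $r=5$ is given in \cite{GMP3}. We do not identify the new spaces with log canonical models, and we do not answer the question of \cite{GMP3} of classifying all open substacks with proper moduli spaces.

\medskip
We now describe the method informally.

\subsection*{Limits as maxima}
Let $X$ be a curve over a valued field. A non-nodal double point on a model of $X$ corresponds to an open subset of the Berkovich curve which is a double cover of a disc. These subsets come in finitely many concentric families, and a model is a packing of them. Their radii identify the set of models with a finite union of polyhedra $P(X)$. The weights define a linear function $F$ on $P(X)$, and a special fiber is $w$-stable exactly when its model is a local maximum of $F$.

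For example, take $r=3$. Let $X$ be smooth, with stable reduction a non-hyperelliptic curve together with a chain of two elliptic bridges, and let the three nodes have thicknesses $a,b,c$. Each bridge can be contracted to a tacnode, and
\[
P(X)=\{0\le t_1\le a,\ \ 0\le t_2\le c,\ \ t_1+t_2\le b\},\qquad F=w_3(t_1+t_2).
\]
If $w_3=0$, every model is stable. If $w_3>0$, the stable models form a vertex when $b\ge a+c$ and an edge when $b<a+c$. The interior of that edge gives the closed limit.

In general $P(X)$ is not convex, because hyperelliptic subcurves can overlap. Admissibility ensures that local maxima are nevertheless global and form a convex set. Openness, existence of limits and uniqueness of closed limits all follow from this. In particular we never classify the degenerations of hyperelliptic subcurves, which depend on the characteristic. For instance, $y^2=x^3(x+t)^2$ has two cusps in characteristic two, and a cusp and a node otherwise.

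Several ideas are borrowed. The exchange of $A_k$-singularities with $H_k$-curves is from \cite{ASW}, and Lemma \ref{L:shrink} is a characteristic-free form of \cite[Proposition 7.2]{Fed}. Stability with respect to a numerical weight follows \cite{HL}. Contractions governed by a radius appear in genus one in \cite{RSW}, and \cite[\S1.1]{GMP3} proposes a logarithmic theory of hyperelliptic contractions.

\subsection*{Roadmap}
Sections \ref{S:H} and \ref{S:stability} define $H_k$-subcurves and $w$-stability, and show how admissibility controls overlaps. Section \ref{S:discs} studies double covers of discs in a Berkovich curve. Section \ref{S:polyhedron} constructs $P(X)$ and analyzes the maxima of $F$. Section \ref{S:segments} shows that segments in $P(X)$ come from one-parameter subgroups. Section \ref{S:local} constructs \'etale local quotient presentations, although stabilizers need not be linearly reductive. Section \ref{S:proof} proves Theorem \ref{T:main}, and Section \ref{S:limits} contains the two negative results.

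\subsection*{Conventions}
Curves are reduced, and individual curves are taken over algebraically closed fields. We assume $2g-2+n+3d>0$, and $r\le2g-2$ if $n=d=0$. Following \cite[Definition 2.1]{ASW}, a stack $\cM$ is \emph{weakly proper} over $\ZZ$ if it is of finite type and universally closed, and satisfies the following condition. For any valuation ring $V$ and any two generically isomorphic maps $\Spec V\to\cM$ whose special points are closed in $\cM\times\Spec V$, these special points are equal.

\section{$A_k$-singularities and $H_k$-curves}\label{S:H}

A singular point $s$ of a curve is a \emph{double point} if some function vanishes at $s$ with orders on the branches adding up to two. It is then planar, with $b\in\{1,2\}$ branches. Its \emph{type} is $k(s)=2\delta-b+1$, and we call it an \emph{$A_{k(s)}$-singularity} in every characteristic. Type one means a node, and even type means unibranch.

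\begin{defn}[$H_k$-curves]
For $k\ge2$, an \emph{$H_k$-curve} is a connected affine curve $E$ which admits a finite map of degree two to $\bA^1$ and satisfies
\[
k=2p_a(\bar E)+\#(\bar E\smallsetminus E)-1.
\]
Here $\bar E$ is the completion of $E$ by smooth points, called the \emph{ends} of $E$. We write $k=k(E)$.
\end{defn}

There is one end if $k$ is even and there are two if $k$ is odd. The map to $\bA^1$ may be inseparable.

\begin{lemma}\label{L:H}
Let $E$ be an $H_k$-curve over $\kappa$.
\begin{enumerate}
\item Either $E$ is irreducible, or it is a union of two affine lines with one end on each.
\item Every singular point of $E$ has type at most $k$. If one has type $k$, it is the only one, and $\cO(E)$ is $\kappa[z^2,z^{k+1}]$ or $\kappa[(z,z),(z^{(k+1)/2},0)]$. We then call $E$ \emph{monomial}, and this point its \emph{center}. A reducible non-monomial $E$ has at least two singular points.
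\item If $k\ge4$, the degree two map $\bar E\to\PP^1$ is unique up to $\PGL_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear. The sum of the $\delta$-invariants is at most $p_a(\bar E)$ if $E$ is irreducible, and equals $p_a(\bar E)+1$ otherwise. This gives (2) apart from the equations. In the monomial case, let the degree two function $x$ vanish at the center. On the normalization it is $z^2$ or $(z,z)$. The ring $\cO(E)$ is a $\kappa[x]$-subalgebra of its normalization $\tilde\cO$, which has rank two, so it equals $\kappa[x]+x^\delta\tilde\cO$. For (3), $\omega_{\bar E}$ is the pullback of $\cO(p_a-1)$, and by dimension all its sections are pulled back. So the canonical map determines the double cover.
\end{proof}

Let $\cU$ be the stack over $\ZZ$ of triples $(C,\{p_i\}_{i=1}^n,f)$ of the following kind. The curve $C$ is connected and proper of arithmetic genus $g$, with only double points. The $p_i$ are distinct smooth points, $f\colon C\to\PP^e$ has degree $d$, and
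\[
L=\omega_C(\textstyle\sum p_i)\otimes f^*\cO(3)
\]
is ample. This stack is of finite type, with affine diagonal. Let $\cU_r\subset\cU$ be the locus where all singularities have type at most $r$. It is open by Lemma \ref{L:shrink}(3) below. We often write $C$ for the whole triple.

\begin{defn}[$H_k$-subcurves]\label{D:subcurve}
Let $C\in\cU_r$ and $2\le k\le r$. An \emph{$H_k$-subcurve} of $C$ is an open subset $E\subset C$ which is an $H_k$-curve, contains no marked point, and is contracted by $f$. Each end of $E$ lies at a point of $C\smallsetminus E$. An end is \emph{free} if this point is smooth and unmarked. For $k=3$ we require that no end is free.
\end{defn}

Every $H$-subcurve has a non-free end, since otherwise $\bar E=C$, $n=d=0$ and $k\ge2g$.

\begin{lemma}\label{L:same}
Two $H$-subcurves which differ only in finitely many smooth points of $C$ are equal. In particular, a singular point is the center of at most one monomial subcurve.
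\end{lemma}

\begin{proof}
They have the same completion and the same non-free ends. In genus one there are no free ends. In higher genus, one end determines all of them by Lemma \ref{L:H}(3).
\end{proof}

\section{$w$-stability}\label{S:stability}

\subsection{Definition of $w$-stability}
Write $w_E=w_{k(E)}$ and $w_s=w_{k(s)}$, with $w_s=0$ if $s$ is a node or a smooth point. For a collection $\cE$ of $H$-subcurves, let $\partial\cE\subset C$ be the set of points at which their ends lie.

\begin{defn}\label{D:stable}
A point $C\in\cU_r$ is \emph{$w$-stable} if every collection $\cE$ of pairwise disjoint $H$-subcurves satisfies
\begin{equation}\label{E:stable}
\sum_{E\in\cE}w_E\ \le\ \sum_{s\in\partial\cE}w_s .
\end{equation}
\end{defn}

The $w$-stable locus is constructible. Indeed, after stratifying a family and passing to finite covers, we may assume that its components and singular points are constant. Whether a given partial normalization of a subcurve has a degree two map with given ends is then a constructible condition, and a free end varies in a scheme of finite type.

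A collection $\cE$ has at most $g$ members. Hence \eqref{E:stable} involves only finitely many linear forms in $w$.

\subsection{Overlapping subcurves}
Let $w$ be admissible. We call an $H$-subcurve $E$ \emph{dominated} if there is a singular point $s$ with $w_s>w_E$, all of whose branches are ends of $E$.

\begin{lemma}\label{L:private}
Let $E$ be undominated. Let $s$ be a singular point with $k(s)<r$, all of whose branches are ends of $E$. Then $n=d=0$, $C=E\cup\{s\}$, and $k(E)\le g\le k(s)$.
\end{lemma}

\begin{proof}
By (W2), it cannot happen that $s$ is unibranch and $E$ has two ends. So all ends of $E$ lie at $s$, and $E\cup\{s\}$ is open and closed in $C$. Hence $n=d=0$ and $k(E)+k(s)=2g$. If $k(E)>g$, then $E$ is dominated by (W3).
\end{proof}

\begin{prop}\label{P:overlap}
Let $E\ne E'$ be undominated $H$-subcurves of $C$, with $E$ non-monomial.
\begin{enumerate}
\item No end of $E'$ lies at a singular point contained in $E$.
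\item If $E'$ is non-monomial, then $E\cap E'=\varnothing$. If $E'$ is monomial, its center is not in $E$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose an end of $E'$ lies at a singular point $s\in E$. Then $k(s)<k(E)\le r$.

Assume first that all branches of $s$ are ends of $E'$. By Lemma \ref{L:private}, $n=d=0$, $C=E'\cup\{s\}$ and
\[
k(E')\le g\le k(s)<k(E)\le r.
\]
A non-free end of $E$ lies at a singular point $s'\in E'$, and $k(s')\le k(E')<r$. Every component of $C$ passes through $s$, so is a component of $E$. Thus all branches of $s'$ are ends of $E$. Lemma \ref{L:private} now gives $k(E)\le g$, a contradiction.

Otherwise $s$ lies on two components $Z_1,Z_2$ of $C$, of which only $Z_1$ is a component of $E'$. These are the components of $E$, and they meet in at least two points of $E$. Both points are ends of $E'$ on $Z_1$. So $E'$ is irreducible, of odd type. As $Z_1$ is rational, $E'$ contains a singular point $s'$ of $Z_1$. Since $Z_1\cap E\cong\bA^1$, the point $s'$ is unibranch and an end of $E$ lies there. Now $k(s')<k(E')\le r$ and $k(E)$ is odd, so $E$ is dominated by (W2). This is again a contradiction.

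(2) Suppose the assertion fails, so that $E$ and $E'$ meet. No end of $E$ lies at a singular point contained in $E'$. This follows from (1) if $E'$ is non-monomial, and is clear if the center of $E'$ is in $E$. Together with (1) and connectedness, it shows that $E$ and $E'$ differ only in finitely many smooth points. This contradicts Lemma \ref{L:same}.
\end{proof}

\subsection{$A_k^-/A_k/A_k^+$-stability}
Put $\bar w_k=1+1/k$ for even $k$. For odd $k$, choose $\bar w_k$ inductively, with $1>\bar w_3>\bar w_5>\dots>0$, so small that $(\bar w_2,\dots,\bar w_{k-1},\eta)$-stability is the same for all $0<\eta\le\bar w_k$. Define
\begin{align*}
\SM(A_k^-)&=\SM(\bar w_2,\dots,\bar w_{k-1}),\\
\SM(A_k)&=\SM(\bar w_2,\dots,\bar w_{k-1},0),\\
\SM(A_k^+)&=\SM(\bar w_2,\dots,\bar w_{k-1},\eta),\qquad 0<\eta\ll1.
\end{align*}

\begin{proof}[Proof of Theorem \ref{T:tower}, assuming Theorem \ref{T:main}]
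The vector $(\bar w_2,\dots,\bar w_{k-1},\eta)$ is admissible for $0\le\eta\le\bar w_k$. Subcurves of weight zero can be removed from a collection violating \eqref{E:stable}. This gives (1) and the left immersion, and Theorem \ref{T:main}(3) gives the right one. For (2), stability changes at only finitely many values of $\eta\in(0,\bar w_k]$. There are no such values if $k=2$ or $k$ is odd.

For (3) we have $r\le4$ and $w_2\gg w_3\gg w_4\ge0$. A minimal collection violating \eqref{E:stable} is a chain or a cycle whose members are joined at tacnodes. Comparing weights leaves three possibilities:
\begin{itemize}
\item an $H_2$-subcurve whose end is not at a cusp, if $w_2>0$;
\item a chain of $H_3$-subcurves whose outer ends lie at nodes, marked points or $A_4$-singularities, if $w_3>0$;
\item an $H_4$-subcurve followed by a possibly empty chain of $H_3$-subcurves, with outer end at a node or marked point, if $w_4>0$.
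\end{itemize}
These are the elliptic tails, elliptic chains and Weierstrass chains excluded in \cite{AFSW}.
\end{proof}

\section{Double discs}\label{S:discs}

Let $K$ be an algebraically closed, spherically complete field with value group $\RR$. Let $R$ be its valuation ring and $\kappa$ its residue field. Every discretely valued field embeds in such a field. Fix a homomorphism $t\mapsto\pi^t$ from $\RR$ to $K^\times$ with $\val(\pi^t)=t$. Let $X\in\cU(K)$. We also write $X$ for the Berkovich curve.

\subsection{Formal fibers}
A \emph{reduced model} is a flat projective $R$-model of the curve $X$ with reduced special fiber. We use the following standard facts \cite{BL,FM,BPR}.
\begin{enumerate}[label=(B\arabic*)]
\item Reduced models correspond to finite sets $S\subset X$ of type II points which meet every irreducible component. The points of $S$, called \emph{vertices}, correspond to the components of the special fiber. The connected components $W$ of $X\smallsetminus S$ are the \emph{formal fibers} of its closed points. The branches at such a point correspond to the \emph{ends} of $W$, that is, the directions at $S$ pointing into $W$. The local ring of the model there consists of the rational functions which are regular and bounded by $1$ on $W$, so it depends only on $W$. Smooth points correspond to open discs. Nodes correspond to open annuli, or to two open discs glued at a node of $X$.
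\item Each direction at a type II point begins with an open annulus, called a \emph{collar}. The slope of $\val\varphi$ in this direction is the order of the reduction of the rescaled function $\varphi$. The preimage, or \emph{tube}, of an affine open subset $E$ of the special fiber is an affinoid with canonical reduction $E$. Rational functions are dense in its algebra.
\end{enumerate}
For singular $X$, the model in (B1) is obtained as follows. Choose a finite map from the normalization to $\PP^1$ for which $S$ is the preimage of the Gauss point, and whose values over the singular points lie in $R$. After composition with a high power of a suitable monic polynomial over $R$, it descends to $X$. Take the integral closure of $\PP^1_R$ in $X$; it is finite by \cite[\S6.4]{BGR}.

For the formal fiber of a point with invariants $b$ and $\delta$, put $\chi(W)=b-2\delta$. For the tube $A$ of $E$, put $\chi(A)=2\chi(\cO_{\bar E})-\#(\bar E\smallsetminus E)$. These equal $1-k$ for an $A_k$-singularity and an $H_k$-curve. All reduced models have the same arithmetic genus. Hence $\chi$ is additive when a formal fiber is cut into tubes and formal fibers.

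\begin{defn}
A \emph{double disc of type $k\ge2$} is the formal fiber of an $A_k$-singularity on a reduced model.
\end{defn}

A disc or annulus contains no double disc, because it embeds in $\PP^1$, whose reduced models have only singularities with $\delta=b-1$.

\begin{lemma}[Shrinking]\label{L:shrink}
Let $W$ be a double disc of type $k$. There is a unique $t_0\in(0,\infty]$ with properties \textup{(1)} and \textup{(2)} below. Moreover \textup{(3)} holds.
\begin{enumerate}
\item For $0\le t<t_0$ there is a unique double disc $W[t]$ of type $k$ obtained from $W$ by removing a half-open annulus of modulus $t$ at each end.
\item The \emph{core} $\bigcap_t W[t]$ is an $A_k$-singularity of $X$ if $t_0=\infty$. It is the tube of a non-monomial $H_k$-curve if $t_0<\infty$.
\item Every singular point of $X$ in $W$ has type at most $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift a function of total order two to a function $x$ on $W$. It is a finite map of degree two onto the open unit disc $\mathbb D$. For an open or closed disc $B\subset\mathbb D$ of positive radius, put $k(B)=1-\chi(x^{-1}B)$. If $B$ is closed, $x^{-1}B$ is the tube of a double cover of $\bA^1$. If $B$ is open, it is a pair of discs or the formal fiber of a point of multiplicity at most two. Slightly enlarging a closed disc, or slightly shrinking an open one, only adds or removes collars, and so preserves $k(B)$.

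Let $B'\subset B$ with $B'$ closed and $B$ open. Each component of $x^{-1}(B\smallsetminus B')$ is finite over an annulus, so it has $b\ge2$ ends. Hence it has $\chi=b-2\delta\le 2-b\le0$, with equality only if it is an annulus. Thus $k(B')\le k(B)$, with equality exactly when $x^{-1}(B\smallsetminus B')$ is a union of annuli.

If $B$ is a small disc around a $K$-point $a$, the normalization of $x^{-1}B$ is a union of discs, so $b$ and $\delta$ are preserved under reduction. Then $k(B)$ is the type of the singular point of $X$ over $a$ if there is one, and $k(B)\le0$ otherwise. This proves (3).

The discs with $k(B)=k$ are nested, since an annulus contains no double disc. By spherical completeness their intersection $B_0$ is a $K$-point or a closed disc. The preimages of the open discs containing $B_0$ are the sets $W[t]$. If there are two ends, $x$ has degree one on each removed annulus, so the two moduli agree. If $B_0$ is a point, an $A_k$-singularity of $X$ lies over it. Otherwise $k(B_0)=k$, and no open disc $B\subset B_0$ has $k(B)=k$. So $x^{-1}B_0$ is the tube of a non-monomial $H_k$-curve.

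For uniqueness, two annuli removed at the same end cannot diverge, since the double disc beyond one would lie in a disc inside the other. So $W[t]$ depends only on $t$. The value $t_0$ is unique because a non-monomial $H_k$-curve has no $A_k$-singularity.
\end{proof}

\begin{lemma}[Expanding]\label{L:expand}
Let $A$ be the tube of an $H_k$-curve $E$ which is open in the special fiber of a reduced model. For small $t>0$, the union $A(t)$ of $A$ with collars of modulus $t$ at its ends is a double disc of type $k$.
\end{lemma}

\begin{proof}
Lift the degree two function on $E$ to a rational function $x$ which is regular on $A$. On short collars, $\log|x|$ grows with slope $2$ if there is one end, and with slope $1$ if there are two. So a multiple of $x$ lies in the local ring of the formal fiber $A(t)$, and its reduction has total order two. The type is $k$ by additivity of $\chi$.
\end{proof}

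If $E$ is non-monomial, the core of $A(t)$ is $A$. If $E$ is monomial, $A(t)[t]$ is the formal fiber of its center. In the same way, each non-nodal singular point $s$ of $X$ is a core. To see this, take $x$ of total order two at $s$, and the component of $\{|x|<c\}$ containing $s$, for small $c$.

\subsection{Models as packings}
From now on $X\in\cU_r(K)$, and a \emph{model} is an extension of $X$ to a point of $\cU_r(R)$.

Let $S_f$ be the finite set of type II points at which $f$ has non-constant reduction. The map $f$ extends to a reduced model exactly when its vertex set contains $S_f$. An open disc in $X$ is \emph{plain} if it contains no marked point, no singular point and no point of $S_f$. Let $\Gamma$ be the complement of the union of all plain discs.

We apply the stable reduction theorem to the pointed normalization of $X$. It says that $\Gamma$ is a finite metric graph, with edges of infinite length ending at marked or singular points. Let $S^*$ be the finite set consisting of $S_f$, the points of positive genus, and the type II points of valence at least three in $\Gamma$. The part of $X$ over a finite open segment of $\Gamma\smallsetminus S^*$ is an annulus.

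An end of a double disc $W$ is \emph{free} if the component of $X\smallsetminus W$ beyond it lies in a plain disc. We call $W$ \emph{allowed} if it has type at most $r$, contains no marked point and no point of $S_f$, and has no free end when its type is three. As in Section \ref{S:H}, an allowed double disc has a non-free end.

\begin{lemma}\label{L:packing}
Taking formal fibers of non-nodal singular points is a bijection from models to sets of pairwise disjoint allowed double discs covering the non-nodal singular points of $X$. The vertices of a model are the boundary points of its double discs and the points of $S^*$ outside these discs.
\end{lemma}

\begin{proof}
Given the discs, let $S$ be the set of vertices in the statement. It meets every component of $X$, because $L$ is ample on $X$ and a double disc contains no complete curve. The other components of $X\smallsetminus S$ are discs with at most one marked point, annuli, and pairs of discs glued at a node. So $S$ defines a reduced model with the required singularities.

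The degree of $L$ is positive at each vertex in $S^*$. A branch of an $A_k$-singularity contributes $k$ to the degree of $\omega$ if $k$ is even, and $(k+1)/2$ if $k$ is odd. So positivity at a boundary point can fail only for a free end of type three, or for a cuspidal curve with $(g,n,d)=(1,0,0)$. Both are excluded.

Conversely, the double discs of a model are allowed and cover the non-nodal singular points. Its vertex set contains $S$, since formal fibers of nodes and smooth points miss $S^*$. Any further vertices would produce a contracted smooth rational component whose only special points are at most two nodes or marked points. This contradicts ampleness.
\end{proof}

In particular, a plain disc attached to a vertex of a model is the formal fiber of a smooth unmarked point. So the two uses of the word ``free'' agree.

\subsection{Concentric families}
A \emph{family} is the set of all allowed double discs with a given core. It is \emph{persistent} if the core is a point. Otherwise its \emph{children} are the formal fibers of the non-nodal singular points of the reduction of the core. The children are allowed and have smaller type.

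\begin{prop}\label{P:families}
\begin{enumerate}
\item A family $\sigma$ is an increasing chain $W_\sigma(t)$, with $W_\sigma(t)[u]=W_\sigma(t-u)$. The real parameter $t$ ranges over $t\le\rho_\sigma$ if $\sigma$ is persistent, and over $0<t\le\rho_\sigma$ otherwise. Here $\rho_\sigma\le\infty$.
\item If $\rho_\sigma=\infty$, then $\bigcup_tW_\sigma(t)$ is an $H$-subcurve of $X$ of the same type.
\item The set $\Sigma$ of families is finite.
\item If $W_\sigma(t)$ and $W_\tau(t')$ are disjoint for some $t,t'$, then there is $\ell\le\infty$ such that they are disjoint exactly when $t+t'\le\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) and (2). Two members of a family agree after enough shrinking. For an affinoid core, this is the uniqueness of germs of collars. For a point $s$, two functions of total order two at $s$ have leading terms which differ by the same constant on all branches, since the branches are tangent.

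Suppose two members agree up to a parameter $t_1$ and then diverge at some end. That end is free, because each annulus exhibits the continuation of the other as lying in a plain disc. At $t_1$ we obtain two monomial $H_k$-curves with the same completion, the same non-free end and different free ends. As $k\ge5$, this contradicts Lemma \ref{L:H}(3). So the family is a chain.

Let $\rho$ be the supremum of the parameters, and let $W$ be the union of the chain. Let $b$ and $\delta$ be the common invariants of its members. We define a graded subspace $G\subset\bigoplus_{i=1}^b\kappa[z_i]$ of codimension $\delta$.
\begin{itemize}
\item If $\rho<\infty$, the boundary points converge to type II points, by spherical completeness. So $W$ is a formal fiber, with invariants $b$ and $\delta$ by additivity of $\chi$. Choose coordinates $z_i$ on its collars. Let $G$ be the space of initial forms of its reduced local ring.
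\item If $\rho=\infty$, the boundary points converge to $K$-points. So $W$ is a connected affine open subcurve of $X$ with $b$ ends, and $p_a(\bar W)=\delta-b+1$. Choose $z_i$ with a simple pole at the $i$th end, scaled so that $|z_i|=|\pi^{-t}|$ on the boundary of $W_\sigma(t)$ for large $t$. Let $G$ be the reduction, degree by degree, of the space of leading polar terms of $\cO(W)$. Its codimension is $\delta$ by Riemann--Roch.
\end{itemize}
In both cases, Laurent expansion shows that a homogeneous element of $G$ is the reduction of a rescaled function on $W_\sigma(t)$, for $t$ close to $\rho$. Only degrees below $2\delta$ matter. So for $t$ close to $\rho$, the space $G$ is contained in the space of initial forms of the reduced local ring of $W_\sigma(t)$. The codimensions agree, so the two spaces are equal. Hence $G$ contains an element of total order two. If $\rho<\infty$, this says that $W$ is a double disc. If $\rho=\infty$, it gives a degree two map $W\to\bA^1$.

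(3) We use induction on the type. There are finitely many persistent families. Consider a core with reduction $E$, and let $v$ be a vertex of $E$ carrying a non-free end. The vertices of $E$ determine the core up to finitely many choices. Indeed, non-free ends point along $\Gamma$, and a free end is determined by Lemma \ref{L:H}(3).

Suppose $E$ is irreducible and $v\notin S^*$. Then $E$ is rational with one non-free end and one singular point, which is unibranch. As $E$ is non-monomial, it has a free end and genus at least two. Its child is the largest member of its own family. Otherwise $\bar E$ would have a second degree two map, with a double pole at the non-free end. By induction there are finitely many such $v$.

Suppose $E$ is reducible. It has at least two singular points, so $v\in S^*$. If the other vertex $v'$ is not in $S^*$, then its end is free and $E$ has exactly two singular points. Then $E$ has genus at least two, so one of these points is not a node. The corresponding child has boundary $\{v,v'\}$. By induction, only finitely many double discs of smaller type have $v$ on their boundary. So there are finitely many $v'$.

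(4) Double discs are connected and meet $\Gamma$, so two of them intersect exactly when they intersect in $\Gamma$. As $t$ grows, $W_\sigma(t)\cap\Gamma$ grows at unit speed along the skeleta of the non-free collars, and these contain no branch point of $\Gamma$. So two families can begin to intersect only when two collars meet head-on along an edge. Each such pair of collars imposes an upper bound on $t+t'$.
\end{proof}

\section{The polyhedral set of models}\label{S:polyhedron}

\subsection{Coordinates}
Given a model $\cC$, list its double discs, the children of their families, the children of those, and so on. Each family occurs at most once, and every persistent family occurs. Put $t_\sigma(\cC)=t$ if $W_\sigma(t)$ is on the list, and $t_\sigma(\cC)=0$ if $\sigma$ does not occur. The double discs of $\cC$ are the maximal ones on the list. So $\cC\mapsto(t_\sigma(\cC))$ identifies the set of models with a subset $P(X)\subset\RR^\Sigma$. Define
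\[
F(t)=\sum_{\sigma\in\Sigma}w_{k(\sigma)}\,t_\sigma .
\]

\begin{lemma}\label{L:poly}
$P(X)$ is non-empty and connected, and it is a finite union of closed convex polyhedra.
\end{lemma}

\begin{proof}
Fix the set $\Theta$ of families to which the double discs of a model belong. This fixes the coordinates outside $\Theta$. By Lemma \ref{L:packing} and Proposition \ref{P:families}, the other coordinates are subject only to inequalities $t_\sigma\le\rho_\sigma$ and $t_\sigma+t_\tau\le\ell$, and to $t_\sigma>0$ for non-persistent $\sigma$. The closure $Q_\Theta$ of this set lies in $P(X)$, since $t_\sigma=0$ corresponds to replacing a disc by its children. Repeating such replacements joins any model to the polyhedron $Q_\Theta$ with $\Theta$ the set of persistent families. That polyhedron is non-empty.
\end{proof}

Let $\cC$ be a model with special fiber $C$. For a non-nodal singular point $s\in C$, let $y_s$ denote the change in the coordinate of the family of its formal fiber. For a non-monomial $H$-subcurve $E$, let $x_E$ be the coordinate of the family whose core is the tube of $E$. It vanishes at $\cC$. For a monomial subcurve $E$ with center $s$, put $x_E=y_s$. We say that $E$ \emph{expands} if $x_E>0$.

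\begin{lemma}\label{L:cone}
Near $\cC$, the set $P(X)$ is a translate of the cone $\cD$ on which all other coordinates vanish and the following hold.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item $x_E\ge0$ for non-monomial $E$, and $y_s\le0$ unless $s$ is the center of a monomial subcurve.
\item If $E$ expands and has an end at a non-nodal singular point $s$, then $x_E+y_s\le0$.
\item Expanding non-monomial subcurves are pairwise disjoint, and $y_s=0$ for each $s$ contained in one of them.
\end{enumerate}
At any point of $\cD$, all expanding subcurves are pairwise disjoint.
\end{lemma}

\begin{proof}
Suppose an expanding monomial subcurve with center $s$ meets another expanding subcurve $E$. Then $s\in E$, or an end of $E$ lies at $s$. As $y_s>0$, this contradicts Lemma \ref{L:same}, (D3) or (D2). This proves the last statement.

Given a small vector in $\cD$, enlarge the tube of each expanding $E$ by $x_E$, as in Lemma \ref{L:expand}. Shrink the formal fiber of each remaining $s$ by $-y_s$. The resulting discs are allowed, and they are disjoint by (D2). They define a model with the required coordinates.

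Conversely, a model near $\cC$ lies in some $Q_\Theta$ containing $\cC$, where $\Theta$ indexes its own double discs. Let $\sigma\in\Theta$. There are two cases.

In the first case, $W_\sigma(t_\sigma(\cC))$ is the formal fiber of some $s\in C$. If $t_\sigma(\cC)<\rho_\sigma$, the intersection of the larger members of $\sigma$ consists of this formal fiber, its boundary points, and plain discs. It is the tube of a monomial subcurve of $C$ with center $s$.

In the second case, $t_\sigma(\cC)=0$, and the double discs of $\cC$ meeting the core of $\sigma$ are its children. Each vertex of the core lies in $S^*$ or on the boundary of a child. By Lemma \ref{L:packing}, the core is the tube of a non-monomial $H$-subcurve of $C$.

This gives (D1) and the vanishing of the other coordinates. Conditions (D2) and (D3) hold because the discs of the nearby model are disjoint and children are fixed.
\end{proof}

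\begin{lemma}\label{L:localmax}
$C$ is $w$-stable if and only if $\cC$ is a local maximum of $F$.
\end{lemma}

\begin{proof}
If $\cE$ violates \eqref{E:stable}, put $x_E=1$ for $E\in\cE$ and $y_s=-1$ for $s\in\partial\cE$. This vector lies in $\cD$ and has $F>0$. Conversely, given a vector in $\cD$, put $\cE_u=\{E:x_E>u\}$ for $u>0$. These subcurves are disjoint, and $y_s<-u$ for every non-nodal singular point $s\in\partial\cE_u$. As the weights are non-negative,
\begin{equation}\label{E:layer}
F\ \le\ \int_0^\infty\Big(\sum_{E\in\cE_u}w_E-\sum_{s\in\partial\cE_u}w_s\Big)\,du .
\end{equation}
So $F\le0$ on $\cD$ if $C$ is $w$-stable.
\end{proof}

\subsection{Maxima}
Assume from now on that $w$ is admissible.

\begin{lemma}\label{L:retract}
There is a convex cone $\cD'\subset\cD$ such that each point of $\cD\smallsetminus\cD'$ is joined to $\cD'$ by a path in $\cD$ along which $F$ strictly increases.
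\end{lemma}

\begin{proof}
Define $\cD'\subset\cD$ by two conditions:
\begin{enumerate}[label=(\alph*)]
\item $x_E\le0$ for every dominated $E$;
\item $y_s=0$ for every $s$ contained in an undominated non-monomial subcurve.
\end{enumerate}

Suppose a dominated subcurve $E$ expands, and let $s$ be as in the definition of domination. Decrease $x_E$ to zero, and increase $y_s$ at the same rate. No other expanding subcurve contains $s$ or has an end there, as it would meet $E$. So we stay in $\cD$, and $F$ increases because $w_s>w_E$. Repeating this achieves (a).

Now let $s$ be as in (b). By Proposition \ref{P:overlap}, we have $y_s\le0$, and no expanding subcurve has an end at $s$. So we may increase $y_s$ to zero. This increases $F$, since $k(s)<r$.

It remains to prove convexity. Given (a) and (b), condition (D3) follows from Proposition \ref{P:overlap}(2). We claim that on $\cD'$ the inequality in (D2) holds for every undominated $E$, whether or not it expands. Then $\cD'$ is cut out by linear inequalities.

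The claim is clear unless $y_s>0$. In that case $s$ is the center of an undominated expanding monomial subcurve $E'$. The component of $E$ carrying the end at $s$ is a component of $E'$, so it is rational. It therefore contains a singular point $s'\in E$, and an end of $E'$ lies at $s'$. By Proposition \ref{P:overlap}(1), $E$ is monomial with center $s'$. The required inequality is now (D2) for $E'$.
\end{proof}

\begin{prop}\label{P:max}
Every local maximum of $F$ on $P(X)$ is a global maximum. The maxima form a closed convex set.
\end{prop}

\begin{proof}
Lemma \ref{L:retract} has the following consequences at a point of $P(X)$.
\begin{enumerate}[label=(\roman*)]
\item The set $\cD\cap\{F>0\}$ is connected or empty.
\item If the point is not a local maximum, neither is any nearby point. Indeed, there is then $z\in\cD'$ with $F(z)>0$. Points of $\cD'$ are improved by adding multiples of $z$, and the other points are improved by the lemma.
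\item At a local maximum, $\cD\cap\{F=0\}=\cD'\cap\{F=0\}$, and this set is convex.
\end{enumerate}

Let $p$ be a local maximum, and let $q\in P(X)$ satisfy $F(q)\ge F(p)$. Let $c$ be the largest number such that $p$ and $q$ lie in the same connected component $Z$ of $P(X)\cap\{F\ge c\}$. It exists by Lemma \ref{L:poly}, because a linear function bounded above on a polyhedron attains its supremum.

Consider the local maxima in $Z$ with value $c$. They form a subset of $Z$ which is open, and which is closed by (ii). Suppose it is empty. Then $Z\cap\{F>c\}$ is dense in $Z$, and by (i) it is connected near each point of $Z$. So it is connected, and it contains $p$ and $q$. A path joining them contradicts the maximality of $c$.

Hence $F=c$ on $Z$, and $F(q)=F(p)$. So $p$ is a global maximum, and the set of maxima is connected. It is closed, and it is locally convex by (iii). By the Tietze--Nakajima theorem, a closed, connected, locally convex subset of $\RR^\Sigma$ is convex.
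\end{proof}

\begin{prop}\label{P:bounded}
$X$ is $w$-stable if and only if $F$ is bounded above on $P(X)$.
\end{prop}

\begin{proof}
Let $\cE$ be a collection in $X$ violating \eqref{E:stable}. For $E\in\cE$ with degree two function $x$, the sets $\{|x|<c\}$ with $c\gg0$ are allowed double discs of type $k(E)$. They lie in one family, with $\rho=\infty$. Take one for each $E$, and take small persistent discs at the remaining non-nodal singular points. Now enlarge the former and shrink the discs at $\partial\cE$, all at unit speed. By Proposition \ref{P:families}(4) this is a ray in $P(X)$, and $F\to\infty$ along it.

Conversely, suppose $F$ is unbounded. Then it increases along a ray in some $Q_\Theta$, with direction $(v_\sigma)$. By Proposition \ref{P:families}(2), the families with $v_\sigma>0$ sweep out disjoint $H$-subcurves $E_\sigma$ of $X$. Suppose an end of $E_\sigma$ lies at a non-nodal singular point $s$. Let $\tau\in\Theta$ be the family whose disc contains $s$. Since $E_\sigma$ meets every neighborhood of $s$, we have $v_\sigma+v_\tau\le0$. So $\tau$ is persistent, with core $s$. The estimate \eqref{E:layer} now applies to $(v_\sigma)$, and it shows that $X$ is not $w$-stable.
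\end{proof}

\section{Segments and one-parameter subgroups}\label{S:segments}

Fix $m\gg0$ and let $N=h^0(L^m)$. Let $H$ parameterize objects of $\cU$ together with a basis of $H^0(L^m)$ up to scalars, so that $\cU=[H/\PGL_N]$. For $c\gg0$, the Hilbert point in $\PP^{N-1}\times\PP^e$ and the marked points give a $\GL_N$-equivariant locally closed embedding $H\subset\PP(V)$ over $\ZZ$. Concretely, a basis defines a surjection from $V^\vee$ to the line
\[
\Lambda=\det H^0\big(L^{mc}\otimes f^*\cO(c)\big)\otimes\bigotimes_iL^m|_{p_i}.
\]
After trivializing $\Lambda$ for $X$, a basis of $H^0(X,L^m)$ gives a vector $h\in V_K$. We call it a \emph{basis for} a model $\cC$ if it is an $R$-basis of $H^0(\cC,L^m)$. In that case $h$ maps $V_R^\vee$ onto the lattice in $\Lambda$ defined by $\cC$.

Let $M$ be $L^m$ or $L^{mc}\otimes f^*\cO(c)$, and let $a$ be the exponent of $L$ in it. A model defines a norm on $H^0(X,M)$ with unit ball $H^0(\cC,M)$. Because the special fiber is reduced, this norm is
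\[
\|\xi\|=\max_v|\xi|_v ,
\]
where $v$ runs over the vertices. Here $|\xi|_v$ is measured against a generator of $M$ at $v$, and it depends only on $v$. Along a collar avoiding $S_f$ and the marked points, a generator is $(dz/z)^a$ times a power of a coordinate of $\PP^e$. By Lemmas \ref{L:packing} and \ref{L:cone}, the vertex set varies continuously along collars as the model varies. So for each $\xi$, the function $\|\xi\|$ is continuous on $P(X)$.

\begin{prop}\label{P:segment}
Let $\cC_u$, $0\le u\le1$, be the models along a segment contained in $P(X)$. Let $(\xi_i)$ be a basis for $\cC_0$ such that $(\pi^{c_i}\xi_i)$ is a basis for $\cC_1$. Write $h=\sum_jh_j$ for the weight decomposition with respect to $\lambda=(c_1,\dots,c_N)$.
\begin{enumerate}
\item $(\pi^{uc_i}\xi_i)$ is a basis for $\cC_u$.
\item The function $u\mapsto\min_j(\val h_j+ju)$ is affine on $[0,1]$.
\end{enumerate}
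\end{prop}

\begin{proof}
Fix $0<u_0<1$, and let $C$ be the special fiber there. The direction of the segment and its negative both lie in $\cD$. So $x_E=0$ for non-monomial $E$, and each $s$ with $y_s\ne0$ is the center of a monomial subcurve. If an end of that subcurve lies at a non-nodal singular point $s'$, then $y_{s'}=-y_s$.

Thus the vertex of each component $Z$ of these subcurves moves linearly along an annulus. In a suitable coordinate it lies at $\val z=e_Z(u-u_0)$. The other vertices are fixed. Give weight $le_Z$ to $z^l(dz/z)^a$ on $Z$, and weight zero to sections on fixed components. By the equations in Lemma \ref{L:H}(2), $H^0(C,M)$ is graded by these weights.

Lift a homogeneous basis of $H^0(C,M)$ to sections $\eta_i$, of weights $b_i$. For $u$ near $u_0$, Laurent expansion shows that the sections $\pi^{-b_i(u-u_0)}\eta_i$ have norm one and unchanged reductions. So they form an orthonormal basis for $\|\cdot\|_u$.

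It follows that each function $\log\|\xi\|_u$ is convex on $(0,1)$, and that the logarithm of the norm on $\det H^0(X,M)$ is affine there. The weights $b_i$ are locally constant in $u_0$, so the slopes are bounded uniformly in $\xi$. By continuity, both statements therefore extend to $[0,1]$.

Take $M=L^m$. Convexity gives $\|\pi^{uc_i}\xi_i\|_u\le1$, and the wedge of these vectors has norm one. This proves (1). By (1), the function in (2) is the valuation of the lattice defined by $\cC_u$ in $\Lambda$. The determinant factor varies affinely, and the lattices in $L^m|_{p_i}$ do not depend on the model. This proves (2).
\end{proof}

For norms on $H^0(X,L^m)$, put $\dist(\nu,\nu')=\sup_{\xi\neq0}|\log\nu(\xi)-\log\nu'(\xi)|$. Suppose $\nu_u$ has orthonormal basis $(\pi^{uc_i}\xi_i)$. Then $\nu_u$ is the largest ultrametric norm bounded by $\nu_0^{1-u}\nu_1^u$. So any two paths of this form with $\nu_0=\nu_0'$ satisfy
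\begin{equation}\label{E:convex}
\dist(\nu_u,\nu'_u)\le u\dist(\nu_1,\nu_1'),\qquad \dist(\nu_0,\nu_u)=u\dist(\nu_0,\nu_1).
\end{equation}

\section{\'Etale local presentations}\label{S:local}

In small characteristic the stabilizers can be non-reduced and fail to be linearly reductive. We use the following lemma instead; compare \cite{GMP1} in characteristic zero.

\begin{lemma}\label{L:torus}
The reduced identity component of the stabilizer of a geometric point of $\cU_r$ is a torus.
\end{lemma}

\begin{proof}
This group acts faithfully on the normalization. It acts trivially on every component other than contracted rational ones with one or two special points. So it is solvable, and its unipotent radical can act only on components $Z$ with one special point.

By ampleness, and since $r\le2g-2$ when $n=d=0$, such a $Z$ meets another component $Z'$ in a scheme of length at least three, and $Z'$ is not of the same kind. The unipotent radical fixes $Z'$ pointwise, so it fixes this scheme. Hence it acts trivially on $Z\cong\PP^1$.
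\end{proof}

A stack of finite type over $\ZZ$ with affine diagonal is \emph{locally reductive} if every closed point $x$ has an \'etale neighborhood $[\Spec A/\GL_N]$ which preserves the stabilizer at $x$ \cite{AHH}. The next proof adapts the slicing argument of Keel and Mori \cite[\S4]{KM}.

\begin{prop}\label{P:local}
Every open substack $\cM\subset\cU_r$ is locally reductive.
\end{prop}

\begin{proof}
Write $\cM=[\tilde H/\GL_N]$, where $\tilde H$ is a $\GG_m$-torsor over an open subset of $H$. Make an \'etale extension of the base, so that $x$ is represented by a rational point $h$ of a closed fiber and the torus $T$ of Lemma \ref{L:torus} is split. After conjugation, $T$ is a subtorus of the diagonal torus, so it is defined over the base. The embedding $H\subset\PP(V)$ provides a $T$-stable affine open neighborhood $Y$ of $h$.

Choose $T$-semi-invariant functions on $Y$ which restrict to a regular system of parameters on the orbit of $h$. Let $Z\subset Y$ be their zero scheme. By the slicing criterion, $[Z/T]\to\cM$ is flat at $h$. It is quasi-finite there, because $G_x/T$ is finite, where $G_x$ is the stabilizer. Let $\cW\subset[Z/T]$ be an open neighborhood of $h$ on which the map is flat and quasi-finite. The map is also representable and separated.

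Consider the open and closed subspaces of base changes of $\cW\to\cM$ which are finite over the base. They are parameterized by a representable, separated, \'etale morphism $\cM'\to\cM$ \cite[\S4]{KM}. The subspace $G_x/T$ of the fiber over $x$ defines a point $x'\in\cM'$ with stabilizer $G_x$. Replace $\cM'$ by a quasi-compact neighborhood of $x'$ over which the universal subspace $\cW'\to\cM'$ is finite, flat and surjective. There is a single point $h'$ over $x'$.

The map $\cW'\to\cW$ is \'etale and separated. So $\cW'=[Z'/T]$ with $Z'$ quasi-affine, and $h'$ is a fixed point. Choose a $T$-stable affine neighborhood $Z''$ of $h'$. Shrink $\cM'$ so that its preimage lies in $[Z''/T]$. Since $T$ is linearly reductive, this preimage contains $[Z''_\varphi/T]$ for an invariant function $\varphi$ with $\varphi(h')\ne0$.

Let $\cM''\subset\cM'$ be the locus where the norm of $\varphi$ is invertible. It contains $x'$. Its preimage is a principal open substack $[Z'''/T]$ of $[Z''_\varphi/T]$. Write $\cM''=[Y''/\GL_N]$. The affine scheme $\GL_N\times^TZ'''$ is finite and surjective over the algebraic space $Y''$. So $Y''$ is affine by Chevalley's theorem.
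\end{proof}

\section{Weak properness of $\SM(w)$}\label{S:proof}

\subsection{Openness and existence of limits}

\begin{prop}\label{P:open}
Let $w$ be admissible. Then $\SM(w)$ is open in $\cU$ and universally closed over $\ZZ$. For each $X\in\SM(w)(K)$, the models with $w$-stable special fiber form a non-empty closed convex subset $P^w(X)\subset P(X)$.
\end{prop}

\begin{proof}
Consider a family over a discrete valuation ring with $w$-stable special fiber, and extend scalars to $R$. By Lemma \ref{L:localmax} and Proposition \ref{P:max}, it is a global maximum of $F$. By Proposition \ref{P:bounded}, its generic fiber is $w$-stable. So the $w$-stable locus is stable under generization. It is constructible, hence open.

If $X$ is $w$-stable, then $F$ is bounded above, so it attains its maximum by Lemma \ref{L:poly}. The set of maxima is $P^w(X)$, and it is closed and convex by Proposition \ref{P:max}. Its non-emptiness is the valuative criterion for universal closedness.
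\end{proof}

\subsection{The moduli space}
Let $R_0$ be a discrete valuation ring with uniformizer $\pi$. Put
\[
\Theta_{R_0}=[\Spec R_0[s]/\GG_m],\qquad \overline{ST}_{R_0}=[\Spec\big(R_0[s,t]/(st-\pi)\big)/\GG_m],
\]
where $s$ and $t$ have opposite weights $\pm1$. Each has a unique closed point $0$. A stack is \emph{$\Theta$-reductive}, respectively \emph{S-complete}, if every map to it from $\Theta_{R_0}\smallsetminus0$, respectively $\overline{ST}_{R_0}\smallsetminus0$, extends uniquely over $0$. Uniqueness is automatic when the diagonal is affine.

\begin{theorem}[{\cite[Theorem 5.4]{AHH}}]\label{T:AHH}
A locally reductive algebraic stack of finite type over a noetherian scheme, with affine diagonal, has a separated adequate moduli space if and only if it is $\Theta$-reductive and S-complete.
\end{theorem}

Let $H^w\subset H$ be the $w$-stable locus. In the next two proofs we embed $R_0$ in $R$ with $\pi^1=\pi$.

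\begin{prop}\label{P:S}
$\SM(w)$ is S-complete.
\end{prop}

\begin{proof}
A map from $\overline{ST}_{R_0}\smallsetminus0$ consists of two $w$-stable families $\cC_0,\cC_1$ over $R_0$ with the same generic fiber. By the elementary divisor theorem, there is a basis as in Proposition \ref{P:segment} which is defined over $R_0$, with $c_i\in\ZZ$. Scale $h$ to be a primitive vector of $V_{R_0}$.

The segment from $\cC_0$ to $\cC_1$ lies in $P^w(X)$. So there is $j_0$ with $\min_j(\val h_j+ju)=j_0u$ on $[0,1]$. This means that $\val h_{j_0}=0$ and $\val h_j\ge j_0-j$ for all $j$. Therefore
\[
s^{-j_0}\lambda(s)h=\sum_{j\ge j_0}s^{j-j_0}h_j+\sum_{j<j_0}t^{j_0-j}\,\pi^{j-j_0}h_j
\]
is a nowhere vanishing vector over $R_0[s,t]/(st-\pi)$. It defines an equivariant map to $\PP(V)$ which extends the given one. The origin maps to the reduction of $h_{j_0}$. This is also the reduction of $[\lambda(\pi^{1/2})h]$, so it represents the special fiber of $\cC_{1/2}$. Hence the map lands in $H^w$.
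\end{proof}

\begin{prop}\label{P:Theta}
$\SM(w)$ is $\Theta$-reductive.
\end{prop}

\begin{proof}
A map from $\Theta_{R_0}\smallsetminus0$ consists of a $w$-stable family $\cC_0$ over $R_0$ and a $\GG_m$-equivariant degeneration of its generic fiber in $\SM(w)$. Choose a basis $(\xi_i)$ for $\cC_0$ which splits the induced filtration of $H^0(L^m)$. We obtain a primitive vector $h$ and a cocharacter $\lambda=(c_i)$. The degeneration is $[\lambda(s)h]$. Its limit is $[h_{j_0}]\in H^w(K)$, where $j_0$ is the least weight occurring in $h$.

For $u\ge0$, let $\nu_u$ be the norm with orthonormal basis $(\pi^{uc_i}\xi_i)$. We claim that $\nu_u$ is the norm of a model in $P^w(X)$.

By Proposition \ref{P:open}, there is $\gamma\in\GL_N(K)$ with $\gamma[h_{j_0}]\in H^w(R)$. The set $H^w(R)$ is open in $H(K)$ for the valuation topology. So $\gamma\lambda(\pi^a)[h]\in H^w(R)$ for $a\gg0$. This gives models $\cC^a\in P^w(X)$ whose norms are within a distance $B$ of $\nu_a$, where $B$ depends only on $\gamma$. Let $q_a\in P^w(X)$ be the point at fraction $u/a$ of the segment from $\cC_0$ to $\cC^a$. By Proposition \ref{P:segment}(1) and \eqref{E:convex}, the norm of $q_a$ is within $Bu/a$ of $\nu_u$.

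Consider the distance to $\nu_0$ as a function on the closed convex set $P^w(X)$. It is lower semicontinuous, and it is linear along segments from $\cC_0$. It is positive away from $\cC_0$, since a model is determined by its norm. So it has a positive lower bound on the unit sphere around $\cC_0$, and its sublevel sets are bounded. Hence the points $q_a$ have a limit point in $P^w(X)$ as $a\to\infty$. By continuity its norm is $\nu_u$. This proves the claim.

By Proposition \ref{P:segment}(2), the function $\min_j(\val h_j+ju)$ is now affine on $[0,\infty)$. So it equals $j_0u$, and $h_{j_0}$ is primitive. Then $s^{-j_0}\lambda(s)h$ defines an equivariant map $\Spec R_0[s]\to\PP(V)$. The origin maps to the reduction of $[\lambda(\pi)h]$, which lies in $H^w$ by the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Proposition \ref{P:open}, $\SM(w)$ is an open substack of $\cU$ and is universally closed. By Propositions \ref{P:local}, \ref{P:S} and \ref{P:Theta} and Theorem \ref{T:AHH}, it has a separated adequate moduli space $\overline M(w)$. This space is of finite type \cite[Theorem 6.3.3]{Alp} and universally closed, hence proper. Adequate moduli spaces commute with flat base change and are good in characteristic zero. This proves (2).

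Two generically isomorphic families over a valuation ring define the same map to the separated space $\overline M(w)$. So the closures of their special points meet in the geometric fiber \cite[Theorem 5.3.1]{Alp}. If both points are closed, they are equal. This completes (1).

For (3), only finitely many linear forms occur in \eqref{E:stable}, and a strict violation for $w$ persists for all nearby $w'$.
\end{proof}

\section{Failure of openness and of projectivity}\label{S:limits}

In this section we work over $\CC$, with $d=e=0$. We use the stacks $\overline{\mathcal S}_{m,2}\cong[\bA^{m-1}/\GG_m]$ and $\overline{\mathcal H}_{m,2}\cong[\bA^{2m+1}/\GG_m]$ of \cite[\S3]{ASW}. The first parameterizes pairs of pointed lines glued in an $A_{2m+1}$-singularity. The second parameterizes completed $H_{2m+1}$-curves. They meet only in the monomial curve, and their weights have opposite signs.

The first result shows that (W2) is necessary, up to its boundary, whenever $w_3$ is the largest odd weight.

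\begin{prop}\label{P:notopen}
Let $w$ have non-negative entries, and suppose that $w_3>w_a$ for some even $a<r$. If $g\ge a/2+4$, then $w$-stability is not open. Likewise, $A_5$-stability as defined verbatim in \cite[\S4.1]{ASW} is not open for $g\ge6$.
\end{prop}

\begin{proof}
Let $C'$ be a smooth non-hyperelliptic curve of genus $g-a/2-1$ carrying all the marked points. Attach a line $Z$ to it at a node.

Suppose $a\ge4$. Attach to $Z$, at two nodes, a non-monomial member of $\overline{\mathcal S}_{a/2,2}$. The resulting curve has no $H$-subcurve, so it is $w$-stable. Deform its singularity to $y^2=x^{a+1}(x-t)$ and keep the nodes. The two glued lines become a rational curve $Z'$ with an $A_a$-singularity $s$. Remove from $Z\cup Z'$ the point $s$ and the node on $C'$. What remains is an $H_3$-subcurve, and it violates \eqref{E:stable}.

For $a=4$, the special curve is $A_5$-stable in the sense of \cite{ASW}. The general curve has an elliptic bridge attached at a node and an $A_4$-singularity, which that definition excludes.

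Suppose $a=2$. Attach a smooth elliptic curve to $Z$ at a tacnode. The result is $w$-stable, since $w_2<w_3$. Deforming the tacnode to a cusp produces an $H_3$-subcurve with ends at a node and a cusp. This violates \eqref{E:stable}.
\end{proof}

\begin{prop}\label{P:notproj}
Let $n=0$ and $g\ge7$, and let $w$ be admissible with $r\ge7$. Then $\overline M(w)_\CC$ is not projective.
\end{prop}

\begin{proof}
The stack is smooth. Its nodal locus is open in $\SM_g$ and has complement of codimension at least two. So the pullback of an ample class would have the form
\[
A=a\lambda-b\delta+\sum_{i>0}c_i\delta_i .
\]
Every curve in the closure of $\delta_i$, for $i>0$, has a separating node \cite[Proposition 2.10]{AFSW}.

Let $B_1$ be a general pencil of plane cubics, glued along three base points to a fixed curve of genus $g-3$. Then $\lambda\cdot B_1=1$, $\delta\cdot B_1=9$ and $\delta_i\cdot B_1=0$. Its members are nodal and have no $H$-subcurve, so they are $w$-stable. By Lemmas \ref{L:poly} and \ref{L:cone}, the constant family on such a curve has only one model. So these curves are closed points, and $B_1$ is not contracted in $\overline M(w)$. Hence $a-9b>0$.

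Now glue the members of $\overline{\mathcal S}_{3,2}$ and $\overline{\mathcal H}_{3,2}$ at two nodes to a fixed non-hyperelliptic curve of genus $g-4$. At the monomial curve, the characters of $\lambda$ and $\delta$ are $6$ and $54$, up to a common sign \cite{AFS0}. So $\delta=9\lambda$ on both stacks, and $\delta_i=0$. The class $\lambda$ is positive on $[(\bA^7\smallsetminus0)/\GG_m]$. Since the weights have opposite signs, it is negative on the complete curve $B_2=[(\bA^2\smallsetminus0)/\GG_m]$. The members of $B_2$ have no $H$-subcurve, so they are $w$-stable. But $A\cdot B_2=(a-9b)\,\lambda\cdot B_2<0$, a contradiction.
\end{proof}

\end{document}
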